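\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\grad}{\operatorname{grad}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thrm}{Theorem}

\title{Gaussian fluctuations of Weil-Petersson geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Weil-Petersson geodesic flow on the moduli space of Riemann surfaces is ergodic. The flow is incomplete, and in general the sectional curvatures approach both zero and negative infinity. For every moduli space, we prove the central limit theorem and the almost sure invariance principle for compactly supported H\"older observables of mean zero. The proof combines the vanishing rate of curvature, a Harnack inequality for the curvature operator and integration by parts along spheres. We show that the variance is positive for smooth observables depending only on the surface.
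\end{abstract}

\maketitle

\section{Introduction.}

Fix a genus $g$ and a number of punctures $n$ with $3g-3+n\ge1$. The Weil-Petersson metric on the moduli space $\mathcal M$ of such surfaces is K\"ahler, negatively curved and of finite volume. A geodesic can reach a noded surface in finite time, but almost every geodesic continues forever \cite{Wcbms}. The geodesic flow $\varphi_t$ therefore acts on the unit tangent bundle, preserving the Liouville probability measure $\bP$. We write $\bE$ for the integral and
\[
I_Tf=\int_0^Tf\circ\varphi_t\,dt .
\]

Burns, Masur and Wilkinson proved that the flow is ergodic \cite{BMW}. They list the central limit theorem among the features of compact negative curvature that one hopes to recover. For the compact case see Ratner \cite{Ra} and Denker-Philipp \cite{DP}. For the Teichm\"uller flow see Bufetov \cite{Bu}, and for certain nonpositively curved surfaces see Lima-Matheus-Melbourne \cite{LMM}. When $3g-3+n=1$, Burns, Masur, Matheus and Wilkinson model the Weil-Petersson flow by a Young tower and prove exponential mixing \cite{BMMW2}; limit laws for towers are given in \cite{MN}. In all other cases they show that mixing is at best polynomial \cite{BMMW1}. The usual route to a central limit theorem requires an integrable rate of mixing, and no such rate is available; see the discussion in \cite{GM}.

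The obstacle named in \cite{BMMW1} is the approach of sectional curvatures to zero. Wolpert showed that the sectional curvature is at most $-c\sigma^7$, for $\sigma$ the product of the short geodesic-lengths, and he anticipated the exponent three \cite{Wvan}. We carry the study of vanishing curvature through to the statistics of geodesics.

\begin{thrm}
Let $f$ be a compactly supported H\"older function on the unit tangent bundle of $\mathcal M$ with $\bE f=0$. There are constants $\varsigma\ge0$ and $c>0$ such that $\bE(I_Tf)^2=\varsigma^2T+O(T^{1-c})$. On an extension of the probability space there is a standard Brownian motion $B$ such that almost surely
\[
I_Tf=B(\varsigma^2T)+O(T^{1/2-c}).
\]
If $f$ is the lift of a nonzero smooth function on $\mathcal M$, then $\varsigma>0$.
\end{thrm}

In particular $I_Tf/\sqrt T$ converges in law to the centered Gaussian of variance $\varsigma^2$. The functional central limit theorem and the law of the iterated logarithm also follow. The hypothesis $\bE f=0$ is a restriction, since subtracting a constant destroys compact support. For general compactly supported $f$ we obtain the Gaussian error term in the ratio ergodic theorem, Corollary \ref{ratio}. We do not prove a central limit theorem for $I_Tf-T\,\bE f$ when $\bE f\neq0$.

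Our approach uses neither a tower nor a rate of mixing. We write $f$ as the divergence of a vector field and split the field into its stable and unstable parts. The two divergences behave as a backward and a forward martingale increment. The task is to show that they have a moment of order greater than two. Two curvature estimates enter. The first is the upper bound with exponent three; our argument needs an exponent less than four. The second is a Harnack inequality, which bounds the covariant derivative of the curvature operator by the operator itself, even on almost flat planes.

Several ideas come from earlier work. Both curvature estimates rest on Wolpert's lower bound for the Green's function \cite{Wvan}. They also use the positivity observed by Wu \cite{Wu} and a variation formula of Liu-Sun-Yau \cite{LSY}. The unstable divergence comes from Ruelle's theory of linear response \cite{Ru}. Forward-backward martingale decompositions are due to Lyons-Zheng \cite{LZ}. Leafwise integration by parts is the basis of \cite{GL}, and we use it for a quantitative form of Hopf's argument. The last step is the block method of Philipp-Stout \cite{PS}.

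\section{Preliminaries.}

We pass to a finite manifold cover $M$ of $\mathcal M$. Its unit tangent bundle $V$ is connected and carries the Sasaki metric. Let $X$ be the generator of the flow. Divergences on $V$ are taken with respect to $\bP$. The positive constants $C,c$ may change from line to line and may occur as exponents. They depend only on $M$ and on parameters that have been fixed.

For a simple closed geodesic $\alpha$, let $\rho_\alpha$ be the multiple of $\ell_\alpha^{1/2}$ for which $\lambda_\alpha=\grad\rho_\alpha$ has norm tending to one as $\ell_\alpha\to0$. Fix a small $\rho_0<1$, so that the curves with $\rho_\alpha\le4\rho_0$ are disjoint. A curve is \emph{short} if $\rho_\alpha\le\rho_0$. Put
\[
\rho=\min\big(\rho_0,\min_\alpha\rho_\alpha\big),\qquad \sigma=\prod_{\alpha\ \mathrm{short}}\ell_\alpha\ \ge\ c\rho^{C}.
\]
We collect the known facts that are needed. The complex structure is denoted $J$ and the curvature tensor $R$.

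\begin{theorem}\label{known}
\begin{enumerate}
\item[(a)] \textup{\cite[Lemma 3.12, Theorem 4.7]{Wbhv}} For the curves with $\rho_\alpha\le4\rho_0$, the vectors $\lambda_\alpha,J\lambda_\alpha$ have Gram matrix $1+O(\rho_0^6)$, and
\[
\nabla_v\lambda_\alpha=3\rho_\alpha^{-1}\langle v,J\lambda_\alpha\rangle J\lambda_\alpha+O(\rho_\alpha^3|v|).
\]
\item[(b)] \textup{\cite{BMW,Weq}} The function $\rho$ is comparable to the distance to the boundary of the completion. The injectivity radius of $M$ is at least $c\rho^C$, and $|\nabla^kR|\le C_k\rho^{-2-k}$ for each $k$.
\item[(c)] \textup{\cite{BMW}} Along a complete geodesic, $\|D\varphi_t\|\le C(\min_{[-t,t]}\rho)^{-C}$ for $0\le t\le1$.
\item[(d)] The set of surfaces having distinct short curves with $\rho_{\alpha_i}\le a_i$ has volume at most $C\prod a_i^4$.
\end{enumerate}
\end{theorem}

Part (d) follows from Bers' bounded pants decompositions and the Fenchel-Nielsen formula for the volume form \cite{Wcbms}. The function $\rho$ is $2$-Lipschitz. So (d) and the invariance of $\bP$ give, for $L\ge1$,
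\begin{equation}\label{thin}
\bP(\rho\le\epsilon)\le C\epsilon^4,\qquad \bP\big(\min_{[0,L]}\rho\le\epsilon\big)\le CL\epsilon^3 .
\end{equation}

For a unit vector $v$ put $r_\alpha^2=\langle v,\lambda_\alpha\rangle^2+\langle v,J\lambda_\alpha\rangle^2$ and $s_\alpha=\rho_\alpha+r_\alpha$. Along a geodesic, while $\rho_\alpha\le4\rho_0$, part (a) gives
\begin{equation}\label{clairaut}
|\rho_\alpha'|\le r_\alpha,\qquad |r_\alpha'|\le C\rho_\alpha^3,\qquad(\rho_\alpha^2)''\ge2r_\alpha^2-C\rho_\alpha^4 .
\end{equation}
The second relation is the Clairaut relation of \cite{BMW}. With the product and the sum taken over short curves, define on $V$
\[
\bar s=\prod s_\alpha,\qquad\Omega=\bar s^{\,-7/2}\Big(1+\sum s_\alpha\rho_\alpha^{-10/3}\Big).
\]

\begin{lemma}\label{weight}
The function $\Omega$ is integrable. There is a constant $0<h<1/4$ such that along every geodesic defined on $[-2h,2h]$,
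\[
\Big(\max_{[-2h,2h]}\rho^{-7/3}\Big)\Big(\int_{-h}^0\sigma^3dt\Big)^{-7/12}\le C\int_{-2h}^{2h}\Omega\,dt .
\]
\end{lemma}

\begin{proof}
By (a) and (d), the probability of having short curves with $\rho_{\alpha_i}\le a_i$ and $s_{\alpha_i}\le b_i$ is at most $C\prod a_i^4b_i^2$. Decompose dyadically, with $a_i\le b_i\le4$. In each term of $\Omega$, a curve contributes a factor $a^4b^{-3/2}$ or $a^{2/3}b^{-1/2}$. Both have finite dyadic sums, so $\bE\,\Omega<\infty$.

For $h$ small, a curve that is short at some time of $[-2h,2h]$ has $\rho_\alpha\le4\rho_0$ throughout. By (\ref{clairaut}) its $s_\alpha$ varies by a bounded factor. If the curve is short for only part of the time, then $s_\alpha\ge c$. Hence $\bar s$ also varies by a bounded factor.

We claim that for small $\eta$ we have $\rho_\alpha\ge\eta s_\alpha(0)$ outside a set of times of measure $C\eta$. If $r_\alpha(0)\le\rho_\alpha(0)$, then $\rho_\alpha\ge\rho_\alpha(0)/2$ throughout. Otherwise (\ref{clairaut}) gives $(\rho_\alpha^2)''\ge r_\alpha(0)^2/2$, and the claim again follows. Taking $\eta$ to be a small constant, we find $\int_{-h}^0\sigma^3\ge c\bar s^{\,6}$. Finally
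\[
\max\rho^{-7/3}\le C\int\big(\rho^{-7/3}+\rho^{-10/3}|\rho'|\big)\,dt\le C\int\Big(1+\sum s_\alpha\rho_\alpha^{-10/3}\Big)dt.\qedhere
\]
\end{proof}

By (b), the set $\{\rho\ge\delta\}\subset V$ is covered by $C\delta^{-C}$ coordinate balls of radius $c\delta^C$ lying in $\{\rho\ge c\delta\}$. In these charts the metric, its inverse, the density of $\bP$ and the horizontal and vertical frames have $C^3$ norm at most $C\delta^{-C}$. We may take the union of the balls to be connected, since lengthening the short curves joins any point to a fixed compact set. Fix a H\"older exponent $0<\theta<1$.

\begin{lemma}\label{solve}
Let $f$ be supported in $\{\rho\ge\delta\}$, with $\bE f=0$ and $\|f\|_{C^\theta}\le1$. For $0<\eta<1$ there is a smooth vector field $e$, supported in $\{\rho\ge c\delta\}$, with
\[
\|e\|_{C^1}+\eta\|e\|_{C^2}+\eta^{-\theta}\|f-\dv e\|_\infty\le C\delta^{-C}.
\]
\end{lemma}

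\begin{proof}
Use a partition of unity, and pass the integral of each piece along a chain of overlapping balls. This reduces the problem to a function with zero integral and compact support in one Euclidean ball. Such a function is the divergence of a compactly supported Lipschitz field: cut off the gradient of its Newtonian potential, and correct the smooth remainder by integrating in one variable at a time. Now mollify at $\eta$ times the scale of the ball.
\end{proof}

\section{The curvature operator and its derivative.}

Tangent vectors to $M$ are harmonic Beltrami differentials on a hyperbolic surface. Let $D$ be the Laplacian of the surface, and let $G$ be the Green's function of $\Delta=-2(D-2)^{-1}$. Integrals in this section are over the surface, with respect to hyperbolic area. We use the following facts from \cite[\S\S2--4]{Wvan}.

The kernel $G$ is the sum over the uniformization group of a positive radial kernel $k_0(d)$, which satisfies $k_0\ge ce^{-2d}$ and $|k_0'|\le Ck$, for
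\[
k(d)=(1+1/d)e^{-2d}.
\]
We have $\int G(p,q)\,dq=1$. If neither point lies in a cusp region, then
\begin{equation}\label{green}
G(p,q)\ge c\sigma^3,
\end{equation}
\cite[Corollary 4]{Wvan}. For a harmonic Beltrami differential $\mu$, the value $|\mu(p)|^2$ is at most $C$ times the integral of $|\mu|^2$ over the unit ball about $p$ in the universal cover. Also $\|\mu\|_\infty\le C\rho^{-1}\|\mu\|_2$. By the Fourier expansion at a cusp, a fixed fraction of $\int|\mu|^2$ lies outside the cusp regions.

Let $\cR$ be the symmetric form on $2$-vectors given by the negative of the curvature operator, and write $\cR[\zeta]=\cR(\zeta,\zeta)$. For an orthonormal pair, $-\cR[\mu\wedge\nu]$ is the sectional curvature.

\begin{proposition}\label{curv}
We have $0\le\cR[\zeta]\le C\rho^{-2}|\zeta|^2$, and $\cR[\mu\wedge\nu]\ge c\sigma^3$ for $\mu,\nu$ orthonormal. For each tangent vector $w$,
\begin{equation}\label{harnack}
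\big|(\nabla_w\cR)[\zeta]\big|\le C\rho^{-1}\log(2/\rho)\,|w|\,\cR[\zeta].
\end{equation}
\end{proposition}

\begin{proof}
Put $e_{i\bar j}=\Delta(\mu_i\overline{\mu_j})$. The Tromba-Wolpert formula \cite{Wchern} is
\begin{equation}\label{TW}
R_{i\bar jk\bar l}=\int\big(e_{i\bar j}\,\mu_k\overline{\mu_l}+e_{i\bar l}\,\mu_k\overline{\mu_j}\big).
\end{equation}
Associate to $\mu\wedge\nu$ the Hermitian kernel $A(p,q)=i\big(\mu(p)\overline{\nu(q)}-\nu(p)\overline{\mu(q)}\big)$, and extend linearly to all $\zeta$. Then $A=\sum A^{i\bar j}\mu_i(p)\overline{\mu_j(q)}$ represents the $(1,1)$ part of $\zeta$. Contracting (\ref{TW}) twice with $A^{i\bar j}$ gives, for a normalizing constant $c_0>0$,
\[
\cR[\zeta]=c_0\iint G(p,q)\big(A(p,p)A(q,q)+|A(p,q)|^2\big);
\]
compare \cite{Wu}. Write $\|A\|_G^2=\iint G|A|^2$. The first term is nonnegative, since $\Delta$ is a positive operator. It is at most $\int|A(p,p)|^2$, and the mean value inequality gives
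\begin{equation}\label{diag}
\int|A(p,p)|^2\le C\|A\|_G^2 .
\end{equation}
So $\cR[\zeta]$ is comparable to $\|A\|_G^2$. Apply the cusp estimate in each variable together with (\ref{green}), and apply the supremum estimate in one variable. We obtain
\begin{equation}\label{twosided}
c\sigma^3\iint|A|^2\le\|A\|_G^2\le C\rho^{-2}\iint|A|^2 .
\end{equation}
For an orthonormal pair, $\int\mu\bar\nu$ is imaginary, so $\iint|A|^2\ge2\|\mu\|_2^2\|\nu\|_2^2$. The first assertions follow.

We next differentiate (\ref{TW}) at the origin of Bers coordinates, where the Christoffel symbols vanish. Let $\Lambda|dz|^2$ be the hyperbolic metric and $\partial=\partial/\partial z$. For the Lie derivative $\partial_m$ in the holomorphic direction $\mu_m$, the area element and the $\mu_i$ have zero derivative, and
\[
\partial_m\overline{\mu_j}=c_1\partial(\Lambda^{-1}\partial e_{m\bar j}),\qquad(\partial_mD)u=c_2\Lambda^{-1}\partial(\mu_m\partial u),
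\]
with absolute constants $c_1,c_2$; see \cite{Wchern}, and \cite[\S1]{TZ} for surfaces with punctures. Integrate by parts once, using $\partial(\Lambda\mu_i)=0$. We find that $\nabla_mR_{i\bar jk\bar l}$ is a linear combination, with absolute coefficients, of the integrals
\[
\int\mu_{a}\,\partial e_{b\bar j}\,\partial e_{c\bar l}\;dx\,dy,\qquad(a,b,c)\ \text{an ordering of}\ (m,i,k).
\]
This is the computation in the proof of \cite[Theorem 3.2]{LSY}.

Let $K$ be the group sum of $k$, so that $|\nabla G|\le CK$ and $\int K(p,q)\,dq\le C$. After contraction, $|(\nabla_w\cR)[\zeta]|$ is bounded by a sum of integrals
\[
C\iiint K(z,p)K(z,q)\,|w(x_0)|\,|A(x_1,p)|\,|A(x_2,q)|,
\]
where $(x_0,x_1,x_2)$ is an ordering of $(z,p,q)$. Bound $w$ by its supremum and apply the Cauchy-Schwarz inequality. It remains to bound the three quantities
\[
\int|A(p,p)|^2,\qquad\iint K|A|^2,\qquad\iint(K*K)|A|^2
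\]
by $C\log(2/\rho)\|A\|_G^2$. The first is (\ref{diag}). For the second, the mean value inequality in one variable replaces $k$ by its average over unit balls, which is at most $Ck_0$. For the third, integration in Fermi coordinates gives $(k*k)(d)\le C(1+d)k(d)$. For $d_0\ge1$, the range $d\le d_0$ therefore contributes at most $Cd_0\|A\|_G^2$. On the range $d>d_0$ the kernel has integral at most $Ce^{-d_0/2}$. This range contributes at most $Ce^{-d_0/2}\rho^{-2}\iint|A|^2$. By (\ref{twosided}) it is enough to take $d_0=C\log(2/\rho)$.
\end{proof}

\section{Estimating the distortion of spheres.}

Along a geodesic with unit tangent $v$, define the symmetric operator $Q$ on $v^\perp$ by $\langle Qz,z\rangle=\cR[v\wedge z]$. Then $c\sigma^3\le Q\le C\rho^{-2}$. Perpendicular Jacobi fields satisfy $Y''=QY$. Their initial values $(Y,Y')$ form the contact distribution $\cH\subset TV$, which is complementary to $X$.

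A \emph{window} is an interval $[-L_-,L_+]$, with $L_\pm\ge1$, on which the geodesic is defined. We call a Jacobi field \emph{stable} if it vanishes at $L_+$, and \emph{unstable} if it vanishes at $-L_-$. These fields satisfy $Y'=-SY$ and $Y'=UY$ respectively, where $S$ and $U$ are symmetric and
\[
S'=S^2-Q,\qquad U'=Q-U^2.
\]
For a fixed window they define smooth distributions $E^s,E^u$, on the open sets where the respective half of the geodesic exists, and $\cH=E^s\oplus E^u$. Each statement about stable fields has an unstable counterpart, obtained by reversing time.

The function $\rho$ changes by at most a factor of two in time $\rho/4$. Riccati comparison on such intervals, together with $S\ge(L_+-t)^{-1}$, gives a constant $a>1$ for which
\begin{equation}\label{ric}
S\ge c\rho^{a-1}\quad(t<L_+),\qquad S\le C\rho^{-1}\quad(t\le L_+-1).
\end{equation}
Introduce the \emph{clock}
\[
\chi=\rho^a,\qquad\tau(s,t)=\int_s^t\chi(\varphi_ux)\,du.
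\]
For a stable field and $s\le t$, the bounds (\ref{ric}) give
\begin{equation}\label{contract}
|Y(t)|\le e^{-c\tau(s,t)}|Y(s)|,\qquad\int_s^{L_+}\rho^{a-1}|Y|\le C|Y(s)| .
\end{equation}
For a small constant $c_*$, define
\[
\Theta(x)=\Big(\int_{-\infty}^{\infty}e^{-c_*|\tau(0,t)|}\,\Omega(\varphi_tx)\,dt\Big)^{6/13}\ \ge c.
\]
As in Kac's lemma, we use the invariance of $\bP$ to move the base point to time $t$:
\begin{equation}\label{kac}
\bE\big[\chi\Theta^{13/6}\big]=\bE\Big[\Omega\int e^{-c_*|\tau(-t,0)|}\chi\circ\varphi_{-t}\,dt\Big]\le\frac2{c_*}\,\bE\,\Omega<\infty .
\end{equation}

A leaf of $E^s$ consists of the inward normals to a sphere of radius $L_+$. The conditional measure of $\bP$ on the leaf is the round measure on directions at the center. It equals $\cJ^{-1}$ times the Riemannian volume of the sphere, where $\cJ$ is the Jacobian of the exponential map. Along the geodesic, $(\log\cJ)'=-\tr S$. We give the bundle $v^\perp$ over $V$ its induced connection.

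\begin{proposition}\label{dist}
For almost every $x$, every window with $L_+\le L$, $L\ge3$, and every $w=(y,-Sy)\in E^s$ with $|y|=1$,
\[
|w(\log\cJ)|+|\nabla_wS|\le C\rho^{-C}\,\Theta\,\log^2L .
\]
\end{proposition}

\begin{proof}
Choose a symmetric $N_0$ with $c\rho/2\le N_0\le c\rho$, for $c$ small. In this proof $U$ is the Riccati solution on $[0,L_+]$ with $U(0)=N_0^{-1}-S(0)\ge1$. By comparison, $(1+t)^{-1}\le U\le C\rho^{-1}$. Put $N=(U+S)^{-1}$. Then $N(0)=N_0$, $N(L_+)=0$, $0\le N\le U^{-1}$, and
\begin{equation}\label{Neq}
N'=NU+UN-1=1-NS-SN,\qquad N''=QN+NQ-2SNU .
\end{equation}

\emph{A formula for the distortion.} Vary the geodesic keeping its endpoint at $L_+$ fixed. Let $Y$ be the variation field, with $Y(0)=y$, and denote the covariant variation by a dot. Then
\[
\dot S'=S\dot S+\dot SS-\dot Q+[\mathsf R,S],
\]
where $\mathsf R$ is the compression of $R(v,Y)$ to $v^\perp$, and
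\[
\langle\dot Qz,z\rangle=(\nabla_Y\cR)[v\wedge z]+2\cR(Y'\wedge z,v\wedge z).
\]
By (\ref{Neq}), the function $(\log\cJ)^{\textstyle\cdot}+\tr N\dot S$ has derivative $-\tr N\dot Q+\tr N[\mathsf R,S]$. It tends to zero at $L_+$. We obtain a form of the Gelfand-Yaglom formula,
\begin{equation}\label{GY}
w(\log\cJ)+\tr(N_0\nabla_wS)=\int_0^{L_+}\big(\tr N\dot Q-\tr N[\mathsf R,S]\big)\,dt .
\end{equation}
As $N_0$ varies, the left side determines both desired quantities, with the loss of a factor $C\rho^{-1}$. So it suffices to bound the right side.

Using Hilbert-Schmidt norms, put
\[
\cE=|Y'|^2+\langle QY,Y\rangle,\qquad\Xi=1+\tr NQN+|NU|^2.
\]
Apply (\ref{harnack}) in an eigenbasis of $N$. For the other terms apply the Cauchy-Schwarz inequality for $\cR$, which gives in particular $|\mathsf R|\le C\rho^{-1}\langle QY,Y\rangle^{1/2}$. Since $NS=1-NU$, the integrand of (\ref{GY}) is at most
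\begin{equation}\label{integrand}
C\rho^{-1}\log(2/\rho)\,|Y|\,\tr QN+C\rho^{-1}\cE^{1/2}\,\Xi^{1/2}.
\end{equation}

\emph{Three integral bounds.} The function $u=|Y|$ is convex and decreasing, and $uu''+u'^2=\cE$. Therefore
\begin{equation}\label{b1}
\int_t^{L_+}\cE\le\int_t^{L_+}\cE\,u^{-1/2}\le3|u'(t)|u(t)^{1/2}\le C\min\big(\rho(x)^{-1},t^{-1}\big).
\end{equation}

Next let $\phi=\frac12\tr N^2$ and $b=N^{1/2}UN^{1/2}$, so that $0\le b\le1$. By (\ref{Neq}),
\[
\phi''=|N'|^2+2\tr NQN-2\tr b(1-b),\qquad|N'+1|^2=2|NU|^2+2\tr b^2 .
\]
Hence $\Xi\le C(\phi''+C)$. We also have $0\le\phi\le C(1+t)^2$, $|\phi'(0)|\le C$ and $\phi'(L_+)=0$. If $2t\le L_+$, integrate against $2t-s$ over $0\le s\le2t$. Otherwise integrate over $[0,L_+]$. In both cases
\begin{equation}\label{b2}
\int_0^t\Xi\le Ct\qquad(1\le t\le L_+).
\end{equation}

Finally let $\Pi_j=[jh,(j+1)h]\cap[0,L_+]$, and let $\Phi_j$ be the maximum of $\rho^{-1}$ on $|t-jh|\le2h$. We have $\tr QN\le\tr QU^{-1}=(\log\det U)'+\tr U$. The integral of $\tr U$ is the logarithmic volume growth of the Jacobi fields with $Y'=UY$. So Theorem \ref{known}(c) gives
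\begin{equation}\label{b3}
\int_{\Pi_j}\tr QN\le C\log(L\Phi_j).
\end{equation}

\emph{Summation.} By (\ref{b3}), the first term of (\ref{integrand}) has integral at most $C\log L\sum u_j\Phi_j^{14/13}$, where $u_j=u(jh)$. Put $b_j=\big(\int_{(j-1)h}^{jh}\sigma^3\big)^{1/2}$. H\"older's inequality gives
\[
\sum u_j\Phi_j^{14/13}\le\Big(\sum u_jb_j\Big)^{7/13}\Big(\sum u_j\Phi_j^{7/3}b_j^{-7/6}\Big)^{6/13}.
\]
The second factor is at most $C\Theta$, by Lemma \ref{weight} and (\ref{contract}). For the first factor, the bound $Q\ge c\sigma^3$ gives $u_jb_j\le C(\int_{\Pi_{j-1}}\cE)^{1/2}$ for $j\ge1$. Apply the Cauchy-Schwarz inequality and (\ref{b1}) on each dyadic range of $j$. We find $\sum u_jb_j\le C\rho(x)^{-1/2}\log L$.

The second term of (\ref{integrand}) has integral at most
\[
C\sup_t\big(\rho^{-1}u^{1/4}\big)\sum_\Pi\Big(\int_\Pi\cE u^{-1/2}\Big)^{1/2}\Big(\int_\Pi\Xi\Big)^{1/2},
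\]
where $\Pi$ runs over $[0,1]$ and the dyadic intervals $[2^i,2^{i+1}]\cap[0,L_+]$, $i\ge0$. The supremum is at most $C\Theta$, again by Lemma \ref{weight} and (\ref{contract}). The sum is at most $C\rho(x)^{-1/2}\log L$, by (\ref{b1}) and (\ref{b2}).
\end{proof}

The proposition only controls derivatives along $E^s$, and this is enough for divergences. Let $P$ be a $C^1$ field of projections on an open subset of Euclidean space, with image $E$ and kernel $E'$. For a vector field $e$, the difference $\omega(e)=\dv(Pe)-\tr(P\,De)$ depends only on the value of $e$. For sections $W$ of $E$ and $W'$ of $E'$,
\begin{equation}\label{proj}
\omega(W)=\dv W-\tr(DW\,P),\qquad\omega(W')=-\dv W'+\tr\big(DW'(1-P)\big).
\end{equation}
In each trace, the section is differentiated only along its own distribution.

We apply (\ref{proj}) in charts, with $E=E^u$ and $E'=E^s\oplus\mathbb RX$. For a frame of $E'$ take $X$ and the fields $W'=(y,-Sy)$, where $y$ runs over a smooth frame of $v^\perp$. The derivative of $S$ along $X$ is $S^2-Q$. By the description of the conditional measures, the Liouville divergence of $W'$ is the divergence of $y$ on the sphere minus $W'(\log\cJ)$. The frame for $E^u$ is chosen in the same way. By (\ref{ric}), the projections $P^u,P^s$ onto $E^u,E^s$ have norm at most $C\rho^{-C}$. We have proved the following.

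\begin{corollary}\label{divs}
Let $e$ be a smooth section of $\cH$, and put $m^u=\dv P^ue$, $m^s=\dv P^se$. Then $\dv e=m^u+m^s$, and for a window contained in $[-L,L]$,
\[
|m^u|+|m^s|\le C\rho^{-C}\big(|e|+|\nabla e|\big)\,\Theta\log^2L .
\]
In a chart, $m^u$ is a smooth function of the point, the $1$-jet of $e$, the operators $S,U$, the restrictions of $\nabla S$ and $d\log\cJ$ to $E^s$, and their unstable counterparts. The derivatives of this function are bounded by a polynomial in $\rho^{-1}$ and the arguments.
\end{corollary}

\section{Integrating by parts.}

From now on the window is $[-L,L]$, unless stated otherwise. Let $V^+$ and $V^-$ be the open sets of vectors whose geodesics exist on $[0,L]$ and on $[-L,0]$. For a function $F$, let $|d^sF|$ be the supremum of $|dF(y,-Sy)|$ over $|y|=1$, and define $|d^uF|$ in the same way.

Fix a Lipschitz function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $\zeta^\pm_\epsilon$ be its value at $\epsilon^{-1}\min\rho$, where the minimum is over the corresponding half of the window. Then $\zeta_\epsilon^\pm$ is Lipschitz, with compact support in $V^\pm$. By (\ref{thin}) and (\ref{contract}),
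\begin{equation}\label{cutoff}
\bE\big(|d^s\zeta^+_\epsilon|+|X\zeta_\epsilon^+|+|d^u\zeta^-_\epsilon|\big)\le CL\epsilon^2 .
\end{equation}

\begin{lemma}\label{ibp}
Let $e$ be a smooth, compactly supported section of $\cH$. Let $F$ be locally Lipschitz on $V^-$, with $F$ and $|d^uF|$ bounded. Then
\[
\bE[m^uF]=-\bE[dF(P^ue)] .
\]
\end{lemma}

\begin{proof}
The field $P^ue$ is bounded, and $m^u$ is integrable by (\ref{kac}). Suppose first that $F$ has compact support in $V^-$. Integrate the divergence of $\zeta_\epsilon^+FP^ue$, and substitute $P^ue=e-P^se$ in the term that differentiates the cutoff:
\[
\bE\big[\zeta^+_\epsilon\big(m^uF+dF(P^ue)\big)\big]=\bE[\zeta^+_\epsilon\dv(Fe)]+\bE[F\,d\zeta_\epsilon^+(P^se)] .
\]
As $\epsilon\to0$, the first term on the right tends to $\bE\dv(Fe)=0$, and the second tends to zero by (\ref{cutoff}). In general, apply this case to $F\zeta_\epsilon^-$ and use (\ref{cutoff}) again.
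\end{proof}

The lemma says that $m^u$ is almost orthogonal to functions of the distant past. We next show that $m^u$ is almost determined by a short stretch of the clock.

Fix $p=17/8$, so that $2<p<13/6$. Fix $0<\eps<1/10$ and $\beta_0>0$, let $T$ be large, and put $H=T^\eps$. If $\tau(0,\ell)\le H$, then $\chi\le2H/\ell$ for half of the times in $[0,\ell]$. By (\ref{thin}) this has probability at most $C(H/\ell)^{4/a}$. We can therefore choose $L=T^\beta$, with $\beta\ge2$, and then $\beta'$, so that
\begin{equation}\label{good}
\tau(0,L/4)\ge H,\qquad\tau(-L/4,0)\ge H,\qquad\min_{[-2L,2L]}\rho\ge2T^{-\beta'}
\end{equation}
hold outside a set of probability $T^{-300}$.

Let $e$ be a smooth, compactly supported section of $\cH$ satisfying
\begin{equation}\label{norm}
|e|+|\nabla e|\le\rho^{C_0},\qquad|\nabla^2e|\le T^{\beta_0}.
\end{equation}
The constant $C_0$ is chosen so that $|P^ue|\le C\chi$ and so that the bound in Corollary \ref{divs} is at most $CH\chi\Theta$.

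Define $L_\pm(x)$ by $\tau(0,L_+)=\tau(-L_-,0)=H$. Let $\widetilde m(x)$ be the value of $m^u$ for the window $[-L_-(x),L_+(x)]$, multiplied by a cutoff. The window is held fixed in taking the divergence. The cutoff is a fixed Lipschitz function, with values in $[0,1]$, of $L_\pm/L$ and $T^{\beta'}\min_{[-L_-,L_+]}\rho$. It equals one under (\ref{good}), and it vanishes if either $L_\pm\ge L/2$ or the minimum of $\rho$ is at most $T^{-\beta'}$.

\begin{lemma}\label{local}
We have $|\widetilde m|\le C\min(H\chi\Theta,T^C)$ and $\|m^u-\widetilde m\|_p\le CT^{-2}$. The function $\widetilde m$ is locally Lipschitz. Its derivative along a Jacobi field $Z$ is at most $CT^C\max_{[-L_-,L_+]}(|Z|+|Z'|)$.
\end{lemma}

\begin{proof}
The bound by $CH\chi\Theta$ is Corollary \ref{divs}. By the same corollary and time reversal, for the other assertions it suffices to consider $S(0)$ and the right side of (\ref{GY}), for finitely many $N_0$. The integrand there is a polynomial in $R,\nabla R,Y,Y',N$ and $NS$.

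The quantities $Y,Y',S(0)$ come from the Dirichlet problem for $-d^2/dt^2+Q$ on $[0,L_+]$. The quantities $N,NS$ are diagonal values of a Green's function and its derivative, for the same operator with the condition $Y'=U(0)Y$ at zero. Where the cutoff is nonzero, we have $0\le Q\le CT^C$ and $L_+\le T^C$. So all these quantities are $O(T^C)$. After rescaling the interval, the resolvent identity shows that they are Lipschitz in $Q$, $U(0)$ and $L_+$, with constant $O(T^C)$. In parallel frames, the variations of $Q,R,\nabla R$ along $Z$ are $O(T^C\max(|Z|+|Z'|))$, by Theorem \ref{known}(b). The same bound holds for the variation of $L_\pm$, since $\chi\ge T^{-C}$. This proves the bound $CT^C$ and the bound on the derivative.

Now assume (\ref{good}). Let $S$ and $\widetilde S$ be the solutions for the endpoints $L$ and $L_+$. For corresponding stable fields, the Wronskian $\langle(S-\widetilde S)Y,\widetilde Y\rangle$ is constant. Evaluate it where the clock reads $2H/3$, and apply (\ref{ric}) and (\ref{contract}). We find
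\begin{equation}\label{wronskian}
|S-\widetilde S|\le CT^Ce^{-cH}
\end{equation}
until the clock reads $H/3$. The same bound then holds on this interval for the differences of $Y,Y',U$ and $N$. After this time, $Y$ and $Y'$ are themselves $O(T^Ce^{-cH})$, and so is the integrand of (\ref{GY}). Hence $|m^u-\widetilde m|\le CT^Ce^{-cH}$ under (\ref{good}). On the complement, apply H\"older's inequality and (\ref{kac}), noting that $300(1/p-6/13)>2+\eps$.
\end{proof}

\begin{proposition}\label{mart}
For $e$ satisfying \textup{(\ref{norm})}, the norms $\|I_Tm^u\|_p$ and $\|I_Tm^s\|_p$ are at most $CT^{1/2+2\eps}$.
\end{proposition}

\begin{proof}
By time reversal and Lemma \ref{local}, it suffices to consider $\widetilde m$. For $0\le t\le T$, put
\[
\Sigma_t=\int_{-t}^0\widetilde m\circ\varphi_s\,ds,\qquad F_t=\int_{-t}^0\psi\big(\tau(s,0)/H\big)\,\widetilde m\circ\varphi_s\,ds .
\]
Here $\psi$ is smooth with values in $[0,1]$, vanishes on $[0,2]$ and equals one on $[3,\infty)$. Let $Z$ be the integral of $|\widetilde m\circ\varphi_s|$ over those $s\in[-T,0]$ with $\tau(s,0)\le3H$. Then $|\Sigma_t-F_t|\le Z$.

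Each window contributing to $F_t$ lies in $[-L+1,0]$ and ends at least $H$ clock units before time zero. So $F_t$ is bounded and locally Lipschitz on $V^-$. A unit unstable field is $O(e^{-cH})$ on each such window. By (\ref{contract}), it changes $\tau(s,0)$ at a bounded rate. Lemma \ref{local} now gives
\[
|d^uF_t|\le C(Z+1).
\]
Let $\|\cdot\|_{p,\chi}$ be the $L^p$ norm for the measure $\chi\bP$. By H\"older's inequality,
\[
Z^p\le CH^{2p-1}\int_{s\le0,\ \tau(s,0)\le3H}(\chi\Theta^p)\circ\varphi_s\,ds.
\]
Moving the base point as in (\ref{kac}), we obtain $\|Z\|_{p,\chi}\le CH^2$.

Put $y(t)=\bE|I_t\widetilde m|^p=\bE|\Sigma_t|^p$ and $\phi(u)=p|u|^{p-2}u$. By stationarity, $y'=\bE[\widetilde m\,\phi(\Sigma_t)]$. Lemma \ref{ibp} gives
\[
y'=\bE\big[\widetilde m\big(\phi(\Sigma_t)-\phi(F_t)\big)\big]-\bE\big[\phi'(F_t)\,dF_t(P^ue)\big]+\bE\big[(\widetilde m-m^u)\phi(F_t)\big].
\]
The first two terms are at most
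\[
CH\,\bE\big[\chi\Theta\,(Z+1)(|\Sigma_t|+Z)^{p-2}\big]\le CH^3\big(y^{1/p}+H^2\big)^{p-2}.
\]
Since $\|F_t\|_p\le CTH$, the last term is at most $CT^{-2}(TH)^{p-1}\le C$. Integrating the differential inequality yields $y(T)^{2/p}\le C(H^4+H^3T)$.
\end{proof}

\begin{corollary}\label{moment}
Let $f$ be supported in $\{\rho\ge\delta\}$, with $\bE f=0$. For every $\eps>0$ and $T\ge1$,
\[
\|I_Tf\|_p\le C_\eps\,\delta^{-C}\,T^{1/2+\eps}\,\|f\|_{C^\theta}.
\]
\end{corollary}

\begin{proof}
Apply Lemma \ref{solve} with $\eta=T^{-1/\theta}$, and write the field as $e+bX$ with $e$ a section of $\cH$. The term $\dv(bX)=Xb$ contributes at most $2\|b\|_\infty$ to the integral. After multiplication by $c\delta^C$, the field $e$ satisfies (\ref{norm}). Now apply Proposition \ref{mart}.
\end{proof}

\section{Analyzing the fluctuations.}

We first show that a slowly varying function of the future is almost independent of the past. In this section $L\ge3$ is arbitrary.

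\begin{proposition}\label{decouple}
Let $F$ and $F'$ be locally Lipschitz on $V^+$ and $V^-$ respectively. Suppose that $|F|,|F'|,|d^sF|,|d^uF'|\le1$ and $|XF|\le\eta\le1$. Then
\[
|\Cov(F,F')|\le C\eta^c\log^2L .
\]
\end{proposition}

\begin{proof}
Let $\delta$ be small. Choose bump functions $\phi_i\ge0$ in the charts of Section 2, with $C^1$ norms at most $C\delta^{-C}$, whose sum $\phi$ is at most one and equals one on $\{\rho\ge\delta\}$. In one chart, absorb the density of $\bP$ into $\phi_i$ and consider
\[
\Gamma(z)=\int\phi_i(x)\,F(x+z)\,F'(x)\,dx,\qquad|z|\le c\delta^C .
\]
Let $P$ be the projection onto $E^u(x)$ along the translate of $(E^s\oplus\mathbb RX)(x+z)$. The frames at $x$ and $x+z$ differ by $O(\delta^{-C}|z|)$, so (\ref{ric}) gives $|P|\le C\delta^{-C}$. For a constant unit vector $e$, formula (\ref{proj}) and Proposition \ref{dist} give
\[
|\dv Pe|\le C\delta^{-C}\big(\Theta(x)+\Theta(x+z)\big)\log^2L .
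\]
Write $F_z=F(\cdot+z)$. If $F$ and $F'$ have compact support in $V^+$ and $V^-$, then
\[
\partial_e\Gamma=\int\phi_iF'\,dF_z\big((1-P)e\big)\,dx-\int F_z\dv(\phi_iF'Pe)\,dx .
\]
Here $F$ is differentiated only along $E^s\oplus\mathbb RX$, and $F'$ only along $E^u$. By (\ref{kac}), the function $\Gamma$ is Lipschitz with constant $C\delta^{-C}\log^2L$. The support condition is removed by multiplying by $\zeta^\pm_\epsilon$ and using (\ref{cutoff}).

Average $\Gamma$ against a mollifier of radius $r\le c\delta^C$, and sum over the charts. We find
\[
\bE[FF']=\sum_i\bE[\phi_i\,F_i\,F']+O\big(\delta^4+r\delta^{-C}\log^2L\big),
\]
where $F_i$ is the mollification of $F$ in chart $i$. We can write $F_i(x)=\bE[Fk]$, where $k$ is a probability density supported in $\{\rho\ge c\delta\}$ with $C^1$ norm at most $C(r\delta)^{-C}$. The density $k'=\phi/\bE\phi$ satisfies $\bE[Fk']=\bE F+O(\delta^4)$. The function $k-k'$ has compact support and mean zero. By the bound on $XF$ and Corollary \ref{moment}, for $\ell\ge1$,
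\[
|\bE[F(k-k')]|\le\ell^{-1}\|I_\ell(k-k')\|_1+2\ell\eta\le C(r\delta)^{-C}\ell^{-1/3}+2\ell\eta .
\]
Altogether
\[
|\Cov(F,F')|\le C\big(\delta^4+r\delta^{-C}\log^2L+(r\delta)^{-C}\ell^{-1/3}+\ell\eta\big).
\]
Take $\ell=\eta^{-1/2}$, then $r$ a small power of $\eta$, and then $\delta$ a small power of $r$.
\end{proof}

Now fix a compactly supported $f\in C^\theta$ with $\bE f=0$. Constants may depend on $f$, and $\eps$ is always taken small compared to the exponents already chosen. Let $\kappa$ be one tenth of the exponent in Proposition \ref{decouple}. By mollifying, choose smooth functions $f_T$ of mean zero, supported in a fixed compact set, with
\[
\|f_T\|_{C^1}\le CT^\kappa,\qquad\|f-f_T\|_{C^{\theta/2}}\le CT^{-\kappa\theta/2}.
\]
Corollary \ref{moment} gives, for $t\le T$,
\begin{equation}\label{smooth}
\|I_tf_T\|_p\le CT^{1/2+\eps},\qquad\|I_t(f-f_T)\|_p\le CT^{1/2-\kappa\theta/4}.
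\end{equation}
On a fixed compact set, a stable field has $|Y'|\le C|Y|$. By (\ref{contract}), the integral of $|Y|$ over the visits to this set is at most $C|Y(0)|$. So for $t\le L-1$,
\begin{equation}\label{lip}
|d^sI_tf_T|\le CT^\kappa,\qquad|XI_tf_T|\le C .
\end{equation}

\begin{lemma}\label{cond}
There is $c_3>0$ with the following property. Let $t\le T$ and $T+1\le L\le T^2$. Let $F'$ be locally Lipschitz on $V^-$, with $|F'|\le1$ and $|d^uF'|\le CT^\kappa$. Then for $j=1,2$,
\[
\big|\Cov\big((I_tf_T)^j,F'\big)\big|\le CT^{j/2-c_3}.
\]
\end{lemma}

\begin{proof}
Truncate $I_tf_T$ at $\pm T^{1/2+\kappa}$. By (\ref{smooth}), this changes its $j$th power by $O(T^{j/2+p\eps-\kappa(p-j)})$ in $L^1$. Divide the truncated power by $CT^{j/2+j\kappa}$, and divide $F'$ by $CT^\kappa$. By (\ref{lip}), Proposition \ref{decouple} applies with $\eta=T^{-1/2}$. The covariance for the truncated power is therefore $O(T^{j/2+3\kappa-5\kappa}\log^2T)$.
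\end{proof}

We can now prove the invariance principle.

\begin{theorem}\label{main}
Let $f$ be a compactly supported H\"older function on $V$ with $\bE f=0$. There are $\varsigma\ge0$ and $c>0$ such that $\bE(I_Tf)^2=\varsigma^2T+O(T^{1-c})$. On an extension of $(V,\bP)$ there is a standard Brownian motion $B$ with $I_Tf=B(\varsigma^2T)+O(T^{1/2-c})$ almost surely.
\end{theorem}

\begin{proof}
We begin with the variance $\mathsf v(t)=\bE(I_tf)^2$. For $T=t+t'$,
\[
\mathsf v(t+t')-\mathsf v(t)-\mathsf v(t')=2\,\bE\big[I_tf\cdot(I_{t'}f)\circ\varphi_{-t'}\big].
\]
Replace $f$ by $f_T$, and truncate the second factor at $\pm T^{1/2+c_3/2}$. By (\ref{smooth}), the error is $O(T^{1-c})$. Lemma \ref{cond}, with the unstable counterpart of (\ref{lip}), bounds the remaining term by $CT^{1-c_3/2}$. So $\mathsf v$ is additive up to $O(T^{1-c})$. It follows that $\lim_k2^{-k}\mathsf v(2^kt)$ exists and differs from $\mathsf v(t)$ by $O(t^{1-c})$ for $t\ge1$. The limit is additive and nonnegative, and hence has the form $\varsigma^2t$.

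We next divide time into blocks. For a large constant $b$, put $T_k=k^b$ and $t_k=T_1+\dots+T_k$, so that $t_k\asymp kT_k$. Let $\gamma_k$ be standard Gaussian variables, independent of each other and of $x$. Put
\[
\xi_k=(I_{T_k}f_{T_k})\circ\varphi_{t_{k-1}},\qquad Z_k=\xi_k+\gamma_k,
\]
and let $\cF_k$ be generated by $Z_1,\dots,Z_k$.

Take a Borel function of $Z_1,\dots,Z_{k-1}$, bounded by one, and average it over the $\gamma_j$. The result is a smooth function of $\xi_1,\dots,\xi_{k-1}$, with partial derivatives bounded by one. Regard it as a function $F'$ of $\varphi_{t_{k-1}}x$, and take $L=T_k^2$. The estimate leading to (\ref{lip}) gives $|d^uF'|\le\sum_{j<k}|d^u\xi_j|\le CT_k^\kappa$. So Lemma \ref{cond} applies. By duality and the variance estimate,
\[
\big\|\bE[Z_k|\cF_{k-1}]\big\|_1\le CT_k^{1/2-c},\qquad\big\|\bE[Z_k^2|\cF_{k-1}]-\varsigma^2T_k\big\|_1\le CT_k^{1-c}.
\]
Also $\|Z_k\|_p\le CT_k^{1/2+\eps}$, so interpolation gives $\|\bE[Z_k|\cF_{k-1}]\|_2^2\le CT_k^{1-c}$. The exponents $c$ here do not depend on $b$. Choose $b\ge2$ so that $\sum T_k^{-c}<\infty$ for each of them and for the exponent $\kappa\theta/4$ in (\ref{smooth}).

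Put $D_k=Z_k-\bE[Z_k|\cF_{k-1}]$. These martingale differences also generate the $\cF_k$. By the preceding bounds and (\ref{smooth}), almost surely
\[
I_{t_k}f=\sum_{j\le k}D_j+O(T_k^{1/2}),\qquad\sum_{j\le k}\bE[D_j^2|\cF_{j-1}]=\varsigma^2t_k+O(T_k).
\]
The Skorokhod embedding for martingales \cite[Theorem A.1]{HH} provides a Brownian motion $B$ and times $\vartheta_j\ge0$ with $\sum_{j\le k}D_j=B(\vartheta_1+\dots+\vartheta_k)$. The conditional mean of $\vartheta_j$ given the past is $\bE[D_j^2|\cF_{j-1}]$, and $\|\vartheta_j\|_{p/2}\le C\|D_j\|_p^2$. Apply the strong law for $L^{p/2}$ martingale differences \cite[Theorem 2.18]{HH}. Since $p>2$, we get almost surely
\[
\sum_{j\le k}\vartheta_j=\varsigma^2t_k+O\big(T_k+T_k^{1+2\eps}k^{2/p+\eps}\big)=\varsigma^2t_k+O(t_k^{1-c}).
\]

It remains to treat the times within a block. Corollary \ref{moment} and dyadic chaining give $\|\max_{t\le T}|I_tf|\|_p\le CT^{1/2+\eps}$. By the Borel-Cantelli lemma, the oscillation of $I_tf$ over the $k$th block is almost surely $O(T_k^{1/2+\eps}k^{1/p+\eps})$. This is $O(t_k^{1/2-c})$, again since $p>2$. Near time $t$, Brownian increments over intervals of length $O(t^{1-c})$ are almost surely $O(t^{1/2-c/3})$. The theorem follows.
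\end{proof}

Applying the theorem to $f-(\bE f/\bE\phi)\phi$ gives the error term in the ratio ergodic theorem.

\begin{corollary}\label{ratio}
Let $f$ and $\phi$ be compactly supported H\"older functions with $\bE\phi\neq0$. There are $\varsigma\ge0$, $c>0$ and a Brownian motion $B$ such that almost surely
\[
I_Tf=\frac{\bE f}{\bE\phi}\,I_T\phi+B(\varsigma^2T)+O(T^{1/2-c}).
\]
\end{corollary}

\section{The variance for functions of the surface.}

The variance can vanish, for example when $f=Xb$ with $b$ smooth and compactly supported. We now consider observables that depend only on the underlying surface. The computation parallels the Pestov identity.

\begin{proposition}\label{positive}
Let $f$ be the lift to $V$ of a nonzero smooth function on $M$, with compact support and mean zero. Then $\varsigma>0$.
\end{proposition}

\begin{proof}
Let $b$ be the component of $\grad f$ perpendicular to $v$, and consider the vertical field $e=(0,b)$. Its divergence is $-\mathsf d\,Xf$, where $\mathsf d=\dim M-1>0$. Take $L=T^\beta$ as in Section 5.

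Let $\cG_s(t,t')$ be the Dirichlet Green's function of $-d^2/dt^2+Q$ on $[s-L,s+L]$. The Jacobi field of $P^ue$ is $\cG_0(t,0)b(0)$ for $t\le0$. The Jacobi field of $P^se$ is $-\cG_0(t,0)b(0)$ for $t\ge0$. Put $\mathcal C(t)=\bE[f\cdot f\circ\varphi_t]$. For $t\le0$ apply Lemma \ref{ibp}. For $t\ge0$ substitute $m^u=-\mathsf d\,Xf-m^s$ and apply its stable counterpart. For $|t|\le T$ we obtain
\[
\bE[m^u\cdot f\circ\varphi_t]=\mathsf d\,\mathcal C'(t)\,1_{t>0}-\bE\langle b(t),\cG_0(t,0)b(0)\rangle .
\]
Integrating over two times gives
\[
\bE[I_Tf\cdot I_Tm^u]=-\mathsf d\,T\,\bE f^2+\mathsf d\,\bE[f\,I_Tf]-\bE\iint_{[0,T]^2}\langle b(t),\cG_s(t,s)b(s)\rangle\,ds\,dt .
\]
The middle term is $o(T)$ by Corollary \ref{moment}.

We may replace $\cG_s$ by $\cG_0$ in the last term, with error $o(1)$. Indeed, suppose that (\ref{good}) holds at both $x$ and $\varphi_Tx$. The argument for (\ref{wronskian}) then shows that the Riccati solutions for the two windows, and hence the Green's functions, differ by $O(T^Ce^{-cH})$ on $[0,T]$. On the exceptional set both integrands are bounded, by (\ref{ric}) and (\ref{contract}).

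The Green's operator $\cG_0$ is positive. So $\bE[I_Tf\cdot I_Tm^u]\le-cT$ for large $T$. A constant multiple of $e$ satisfies (\ref{norm}), and Proposition \ref{mart} now gives $\bE(I_Tf)^2\ge cT^{1-4\eps}$ for every small $\eps$. By the variance estimate of Theorem \ref{main}, this is possible only if $\varsigma>0$.
\end{proof}

Theorem \ref{main} and Proposition \ref{positive} together give the theorem of the introduction.

We close with an expectation. By Corollary \ref{ratio}, the fluctuations of all compactly supported observables are determined, up to Brownian terms, by a single one: the smoothed time spent in a compact part of moduli space. We expect that its fluctuations are also Gaussian. The geodesics constructed in \cite{BMMW1}, which follow the boundary for time $T$, have measure of order $T^{-8}$, too small to be an obstruction. Our argument does not reach this case. A nonzero constant near the boundary is the divergence only of a field that extends to the boundary, and for such a field the weight $\chi$ in (\ref{kac}) is not available.

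\begin{thebibliography}{99}

\bibitem{Bu} A.~Bufetov, \emph{Decay of correlations for the Rauzy-Veech-Zorich induction map on the space of interval exchange transformations and the central limit theorem for the Teichm\"uller flow on the moduli space of abelian differentials}, J. Amer. Math. Soc. 19 (2006).

\bibitem{BMMW1} K.~Burns, H.~Masur, C.~Matheus and A.~Wilkinson, \emph{Rates of mixing for the Weil-Petersson geodesic flow I: no rapid mixing in non-exceptional moduli spaces}, Adv. Math. 306 (2017).

\bibitem{BMMW2} K.~Burns, H.~Masur, C.~Matheus and A.~Wilkinson, \emph{Rates of mixing for the Weil-Petersson geodesic flow II: exponential mixing in exceptional moduli spaces}, Geom. Funct. Anal. 27 (2017).

\bibitem{BMW} K.~Burns, H.~Masur and A.~Wilkinson, \emph{The Weil-Petersson geodesic flow is ergodic}, Ann. of Math. 175 (2012).

\bibitem{DP} M.~Denker and W.~Philipp, \emph{Approximation by Brownian motion for Gibbs measures and flows under a function}, Ergodic Theory Dynam. Systems 4 (1984).

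\bibitem{GM} V.~Gadre and C.~Matheus, \emph{Cusp excursions of random geodesics in Weil-Petersson type metrics}, arXiv:1709.06355.

\bibitem{GL} S.~Gou\"ezel and C.~Liverani, \emph{Banach spaces adapted to Anosov systems}, Ergodic Theory Dynam. Systems 26 (2006).

\bibitem{HH} P.~Hall and C.~C.~Heyde, \emph{Martingale limit theory and its application}, Academic Press, 1980.

\bibitem{LMM} Y.~Lima, C.~Matheus and I.~Melbourne, \emph{Polynomial decay of correlations for nonpositively curved surfaces}, arXiv:2107.11805.

\bibitem{LSY} K.~Liu, X.~Sun and S.-T.~Yau, \emph{Canonical metrics on the moduli space of Riemann surfaces I}, J. Differential Geom. 68 (2004).

\bibitem{LZ} T.~Lyons and W.~Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988).

\bibitem{MN} I.~Melbourne and M.~Nicol, \emph{Almost sure invariance principle for nonuniformly hyperbolic systems}, Comm. Math. Phys. 260 (2005).

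\bibitem{PS} W.~Philipp and W.~Stout, \emph{Almost sure invariance principles for partial sums of weakly dependent random variables}, Mem. Amer. Math. Soc. 161 (1975).

\bibitem{Ra} M.~Ratner, \emph{The central limit theorem for geodesic flows on $n$-dimensional manifolds of negative curvature}, Israel J. Math. 16 (1973).

\bibitem{Ru} D.~Ruelle, \emph{Differentiation of SRB states}, Comm. Math. Phys. 187 (1997); correction and complements, 234 (2003).

\bibitem{TZ} L.~Takhtajan and P.~Zograf, \emph{A local index theorem for families of $\bar\partial$-operators on punctured Riemann surfaces and a new K\"ahler metric on their moduli spaces}, Comm. Math. Phys. 137 (1991).

\bibitem{Wchern} S.~A.~Wolpert, \emph{Chern forms and the Riemann tensor for the moduli space of curves}, Invent. Math. 85 (1986).

\bibitem{Wbhv} S.~A.~Wolpert, \emph{Behavior of geodesic-length functions on Teichm\"uller space}, J. Differential Geom. 79 (2008).

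\bibitem{Wcbms} S.~A.~Wolpert, \emph{Families of Riemann surfaces and Weil-Petersson geometry}, CBMS Regional Conference Series in Mathematics 113, 2010.

\bibitem{Weq} S.~A.~Wolpert, \emph{Equiboundedness of the Weil-Petersson metric}, Trans. Amer. Math. Soc. 369 (2017).

\bibitem{Wvan} S.~A.~Wolpert, \emph{The vanishing rate of Weil-Petersson sectional curvatures}, arXiv:1908.09859.

\bibitem{Wu} Y.~Wu, \emph{The Riemannian sectional curvature operator of the Weil-Petersson metric and its application}, J. Differential Geom. 96 (2014).

\end{thebibliography}

\end{document}
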